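\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\setlist[enumerate]{label=\textup{(}\alph*\textup{)}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\F}{\mathsf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Stable}{\mathsf{Stable}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Quillen stratification for the odd primary Steenrod algebra}
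\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the mod $p$ Steenrod algebra, with $p$ odd. We prove
Palmieri's conjecture that, for every sub-Hopf algebra of $A$, the
quasi-elementary sub-Hopf algebras detect nilpotence and determine the
cohomology up to $F$-isomorphism. We identify this cohomology, up to
$F$-isomorphism, with the invariants of an explicitly presented ring.
We also classify the quasi-elementary sub-Hopf algebras of $A$; there
are more of them than Nakano and Palmieri predicted.
\end{abstract}

\subjclass{Primary 55S10; Secondary 55T15, 16T05, 14L15}
\maketitle

\section{Introduction}

The prime $p$ is odd everywhere in this paper.

Write $A$ for the mod $p$ Steenrod algebra, and $H^*(C)$ for
$\Ext^*_C(\Fp,\Fp)$. Our aim is to describe $H^*(A)$, the Adams
$E_2$-page for the sphere, up to $F$-isomorphism, as Palmieri
\cite{Pal99} did at the prime $2$.

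The graded dual of $A$ is
$A^\vee=\Fp[\xi_1,\xi_2,\dots]\otimes\Lambda(\tau_0,\tau_1,\dots)$,
where $|\xi_n|=2(p^n-1)$, $|\tau_n|=2p^n-1$, $\xi_0=1$, and
\[
\Delta\xi_n=\sum_{i=0}^n\xi_{n-i}^{p^i}\otimes\xi_i,\qquad
\Delta\tau_n=\tau_n\otimes1+\sum_{i=0}^n\xi_{n-i}^{p^i}\otimes\tau_i.
\]
If $C\subseteq A$ is a sub-Hopf algebra, then $C^\vee$ is obtained
from $A^\vee$ by killing some of the $\tau_n$ and the powers
$\xi_n^{p^{c_n}}$, where $0\le c_n\le\infty$ \cite{AM}. We call
$(c_n)$ the \emph{profile} of $C$, and say that it is \emph{finite} if
every $c_n$ is finite. The normal sub-Hopf algebra $D$ has profile
$c_n=n$ and retains all the $\tau_n$.

Let $\Stable(C^\vee)$ be the homotopy category of complexes of
injective $C^\vee$-comodules \cite{HPS,Pal01}. Its unit is $S$, and each
$B\subseteq C$ gives a ring spectrum $HB$, an injective resolution of
$C^\vee\,\Box_{B^\vee}\Fp$.

\begin{definition}\label{def-detect}
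An algebra map is an \emph{$F$-isomorphism} if its kernel consists of
nilpotent elements and each element of its target has a $p^k$th power
in its image. A family of sub-Hopf algebras $B\subseteq C$
\emph{detects nilpotence} if the following hold in $\Stable(C^\vee)$.
\begin{enumerate}
\item A homotopy class of a ring spectrum is nilpotent if it vanishes
in $HB$-homology for all $B$ in the family.
\item A self-map of a finite spectrum is nilpotent if it is nilpotent
in $HB$-homology for all $B$ in the family.
\item A map $f$ out of a finite spectrum is smash-nilpotent if
$1_{HB}\wedge f=0$ for all $B$ in the family.
\end{enumerate}
\end{definition}

Our starting point is the following recent result.

\begin{theorem}[Palmieri {\cite[Theorems 1 and 2]{Pal26}}]\label{thm-pal}
For every sub-Hopf algebra $C\subseteq A$, the algebra $C\cap D$
detects nilpotence in $\Stable(C^\vee)$, and
$H^*(C)\to H^*(C\cap D)^C$ is an $F$-isomorphism.
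\end{theorem}

This leaves $H^*(C\cap D)$ undetermined. At the prime $2$ one finishes
by restricting to elementary sub-Hopf algebras, but Wilkerson
\cite{Wil} showed that these are insufficient at odd primes. Palmieri
proved that the sub-Hopf algebras of $C\cap D$ with bounded profile
detect nilpotence \cite[Theorem 3]{Pal26}, and he conjectured that the
correct family consists of the \emph{quasi-elementary} ones
\cite[Conjecture 6.1]{Pal26}. These are the algebras in whose
cohomology no product of Serre elements is nilpotent
(Definition~\ref{def-quasi}).

The first of our three main results proves this conjecture. Let
$C_\infty\subseteq C$ be dual to $\Fp[\xi_n:c_n=\infty]$, the quotient
of $C^\vee$ by its nilradical.

\begin{maintheorem}\label{main-strat}
Let $C$ be any sub-Hopf algebra of $A$.
\begin{enumerate}
\item The quasi-elementary sub-Hopf algebras of $C$ detect nilpotence
in $\Stable(C^\vee)$.
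\item Form $\varprojlim_Q H^*(Q)$ in bigraded algebras, over the poset
of quasi-elementary $Q\subseteq C$. Then $C_\infty$ acts on this limit,
and both of the maps
\[
H^*(C\cap D)\to\varprojlim_Q H^*(Q),\qquad
H^*(C)\to\Bigl(\varprojlim_Q H^*(Q)\Bigr)^{C_\infty}
\]
are $F$-isomorphisms.
\end{enumerate}
\end{maintheorem}

The conjecture is phrased with $C$-invariants. We use $C_\infty$
because maximal quasi-elementary algebras need not be normal in $C$, so
there is no evident action of all of $C$ on the limit. For any action
of $C$ which makes the first map equivariant, our proof gives the same
conclusion with $C$-invariants.

The second result makes this explicit. Start with the polynomial ring
over $\Fp$ on generators
\[
a_n\quad(\tau_n\ne0\text{ in }C^\vee),\qquad
b_{ns}\quad(0\le s<\min(n,c_n)),
\]
of bidegrees $(1,2p^n-1)$ and $(2,2p^{s+1}(p^n-1))$, and read any other
$a_n$ or $b_{ns}$ as zero. Let $R_C$ be its quotient by the radical of
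the ideal generated by
\begin{equation}\label{eq-rel}
a_ib_{ns}\quad(i\le s),\qquad
\sum_{i+j=N}\Bigl(b_{is}^{\,p^{l-s}}b_{j,l+i}-b_{il}\,b_{j,s+i}^{\,p^{l-s}}\Bigr)
\quad(N\ge2,\ 0\le s<l).
\end{equation}
Write $\zeta_i$ for the conjugate of $\xi_i$. The subscript $\perf$
denotes perfection, the functor which inverts exactly the
$F$-isomorphisms.

\begin{maintheorem}\label{main-ring}
For any sub-Hopf algebra $C\subseteq A$, the formulas
\[
a_n\mapsto\sum_{i=0}^n\xi_{n-i}^{p^i}\otimes a_i,\qquad
b_{ns}\mapsto\sum_{i+j+k=n}\zeta_i^{p^{s+1}}\xi_k^{p^{i+j+s+1}}\otimes b_{j,s+i}
\]
define a coaction of $C_\infty^\vee$ on $R_C$, and
\[
H^*(C\cap D)_\perf\cong(R_C)_\perf,\qquad
H^*(C)_\perf\cong\bigl(R_C^{\,C_\infty}\bigr)_\perf.
\]
\end{maintheorem}

The third result identifies the quasi-elementary algebras. For $r\ge0$,
let $Q(r)$ retain exactly the $\tau_n$ with $n\ge r$, and have profile
\[
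(\underbrace{0,\dots,0}_{n<r/2},\
\underbrace{\lfloor r/2\rfloor,\dots,\lfloor r/2\rfloor}_{r/2\le n<r},\
r,r,r,\dots).
\]

\begin{maintheorem}\label{main-quasi}
The maximal quasi-elementary sub-Hopf algebras of $A$ are the $Q(r)$
for $r\ge0$, and every quasi-elementary sub-Hopf algebra of $A$ lies in
one of them.
\end{maintheorem}

Theorem~\ref{thm-class} lists all the quasi-elementary algebras, maximal
or not. Nakano and Palmieri \cite{NP} announced a classification, which
is restated as \cite[Conjecture 7.1]{Pal26} because its proof is
incomplete. It is false: it omits the profile $(0,2,2,4,4,\dots)$ of
$Q(4)$.

For finite-dimensional Hopf algebras, detection on quasi-elementary
subalgebras goes back to \cite{Wil,Pal97}. Benson, Iyengar, Krause and
Pevtsova \cite{BIKP} proved detection on elementary subgroup schemes
over extension fields, including the case of finite sub-Hopf algebras
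of $A$. Our calculation rests on the theorem of Suslin, Friedlander and
Bendel \cite{SFB1,SFB2} which describes the cohomology of an
infinitesimal group scheme by its one-parameter subgroups.

The paper is arranged as follows. Section~\ref{sec-prelim} fixes
notation. In Section~\ref{sec-one} we compute the one-parameter
subgroups, and in Section~\ref{sec-quasi} we deduce
Theorem~\ref{main-quasi}. Theorems~\ref{main-strat} and~\ref{main-ring}
are proved in Section~\ref{sec-restrict}, and Section~\ref{sec-disc}
gives some consequences. For $p\ge5$, the proof of
Theorem~\ref{thm-pal} in \cite{Pal26} uses one unpublished input, the
nilpotence of the class $b_{nn}$, due to Burklund, Levy and
Pstr\k{a}gowski. We prove that result for all odd $p$ in the appendix,
so nothing here depends on their work being available.

\section{Preliminaries}\label{sec-prelim}

\subsection{Sub-Hopf algebras and conjugation}

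The Adams--Margolis theorem \cite{AM} says that a quotient of $A^\vee$
of the form above is a Hopf algebra exactly when
\begin{equation}\label{eq-AM}
c_{i+j}\ge\min(c_i,\,c_j-i)\quad\text{for all }i,j\ge1,
\end{equation}
and $\tau_{i+j}\neq0$ whenever $\tau_j\ne0$ and $c_i>j$. We call any
sequence satisfying \eqref{eq-AM} a profile. Termwise minima of
profiles are profiles.

Let $P\subseteq A$ be dual to $\Fp[\xi_1,\xi_2,\dots]$. The algebra
$C_\ev=C\cap P$ is both a subalgebra and a quotient of $C$. Let
$\Lambda_C\subseteq C$ be obtained by killing all the $\xi_n$, and
$C_{\ge N}\subseteq C$ by killing $\xi_n$ and $\tau_n$ for $n<N$.

For a commutative $\Fp$-algebra $L$, let $L[[\F]]$ be the skew power
series ring with $\F x=x^p\F$. It is a domain when $L$ is a field. We
identify an algebra map $g\colon P^\vee\to L$ with the series
$\sum g_n\F^n$, where $g_n=g(\xi_n)$. Convolution then becomes
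multiplication of series in the opposite order. Conjugation by a point
$g$ of $\Spec C_\infty^\vee$ acts on $\Spec C^\vee$ by
\begin{equation}\label{eq-conj}
\sum\xi_n\F^n\mapsto g^{-1}\Bigl(\sum\xi_n\F^n\Bigr)g,\qquad
\tau_n\mapsto\sum_i g_{n-i}^{p^i}\tau_i.
\end{equation}
We call $B\subseteq C$ \emph{$C_\infty$-normal} if this action
preserves $\Spec B^\vee$. In that case $H^*(B)$ is a
$C_\infty^\vee$-comodule algebra. For $B=C\cap D$, this action is the
restriction of the one in Theorem~\ref{thm-pal}.

\subsection{Steenrod operations}

The cohomology of an affine group scheme over a perfect field carries
natural, additive, $p$-semilinear operations $\PP^i$ and $\beta\PP^i$
which satisfy the Cartan formula; see \cite[\S11]{May} and
\cite[\S4]{BIKP}. A primitive element $z$ of the coordinate ring gives
classes $h(z)=[z]\in H^1$ and $b(z)=\beta\PP^0h(z)\in H^2$. The only
other operations which can be nonzero on these classes are
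\[
\PP^0h(z)=h(z^p),\qquad \PP^0b(z)=b(z^p),\qquad \PP^1b(z)=b(z)^p.
\]
If $\xi_n^{p^s}$ is primitive in $C^\vee$, we write $h_{ns}$ and
$b_{ns}$ for its two classes. If $\tau_n$ is primitive, we write
$a_n=[\tau_n]$. With May's indexing the operations are also defined in
odd internal degree, and the only nonzero one on $a_n^{p^j}$ is the
$p$th power.

\subsection{Perfection}

If $H$ is graded commutative with respect to total degree, let $H_\perf$
be the colimit of the Frobenius map on its even part. A map is an
$F$-isomorphism if and only if it induces an isomorphism of
perfections. Perfection commutes with filtered colimits, tensor
products over $\Fp$, and equalizers. Since $C^\vee\to C_\infty^\vee$ is
an $F$-isomorphism, we get the following.

\begin{lemma}\label{lem-inv}
If $H$ is a $C^\vee$-comodule algebra, then $H^C\to H^{C_\infty}$ is an
$F$-isomorphism. An $F$-isomorphism of $C^\vee$-comodule algebras, or
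of $C_\infty^\vee$-comodule algebras, induces an $F$-isomorphism on
invariants. \qed
\end{lemma}

\subsection{Serre elements}

\begin{definition}\label{def-quasi}
Let $Q\subseteq A$ have finite profile. A \emph{top primitive} is a
nonzero homogeneous primitive $w\in Q^\vee$ with $w^p=0$. Its
\emph{Serre element} $\sigma(w)$ is $b(w)$ if $|w|$ is even and $[w]$
if $|w|$ is odd. We call $Q$ \emph{quasi-elementary} if no product of
Serre elements is nilpotent.
\end{definition}

Write $Q/w$ for the sub-Hopf algebra dual to $Q^\vee/(w)$. The
Adams--Margolis theorem for $Q/w$ shows that $w$ is a multiple of some
$\tau_n$ or $\xi_n^{p^s}$. In the latter case $\sigma(w)\ne0$, because
in the May spectral sequence only the absent class $h_{n,s+1}$ could
hit $b_{ns}$. So for $Q\subseteq P$ this is
\cite[Definition 5.3]{Pal26}, with the finiteness condition recommended
there.

Every proper sub-Hopf algebra $B\subset Q$ lies in some $Q/w$. Indeed,
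a nonzero element of least degree in the kernel of $Q^\vee\to B^\vee$
is primitive, and we may take $w$ to be its last nonzero $p^k$th power.

\section{One-parameter subgroups}\label{sec-one}

In this section we compute $H^*(B)_\perf$ when $B\subseteq P$ has
finite profile. For a perfect $\Fp$-algebra $L$, put
\[
\OO_L=L[t^{1/p^\infty}]/(t^p),
\]
an ungraded Hopf algebra in which every $t^{1/p^s}$ is primitive. The
\emph{height} of a nilpotent $x\in\OO_L$ is the least $h\geq0$ with
$x^{p^h}=0$. A primitive element is a finite sum
$\sum_{s\ge0}\mu_st^{1/p^s}$, and it has height at most $h$ exactly
when $\mu_s=0$ for all $s\ge h$.

Consider series $X(t)=\sum_{n\ge1}x_n(t)\F^n$ whose coefficients
$x_n\in\OO_L$ have no constant term. We call $X$ \emph{self-commuting}
if $X(u)X(t)=X(t)X(u)$ in $(\OO_L\otimes_L\OO_L)[[\F]]$. Let $V(L)$ be
the set of self-commuting series $Y=\sum y_n\F^n$ with primitive
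coefficients $y_n=\sum_s y_{ns}t^{1/p^s}$. Comparing the coefficients
of $u^{1/p^s}t^{1/p^l}\F^N$, we see that the condition on $Y$ is
\begin{equation}\label{eq-comm}
\sum_{i+j=N}y_{is}\,y_{j,l+i}^{p^i}=\sum_{i+j=N}y_{il}\,y_{j,s+i}^{p^i}
\qquad(N\ge2,\ 0\le s<l).
\end{equation}
If $B\subseteq P$ has profile $(c_n)$, let $V_B(L)$ consist of the
$Y\in V(L)$ for which each $y_n$ has height at most $c_n$.

\subsection{The logarithm}

\begin{lemma}\label{lem-bound}
Let $X\ne0$ be a self-commuting series over a perfect field. Let $x_m$
be its first nonzero coefficient, and let $d$ be the height of $x_m$.
Then $d\le m$, and every $x_n$ has height at most $m+d$.
\end{lemma}

\begin{proof}
Let $v(x)$ be the least exponent of $t$ in $x$, with $v(0)=\infty$.
Thus $x^{p^h}=0$ if and only if $p^hv(x)\ge p$. By hypothesis, each sum
\[
E_N=\sum_{i+j=N}x_i(u)\,x_j(t)^{p^i}
\]
is symmetric in $u$ and $t$. For $N=2m$ this says that $x_m^{p^m}$ is a
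scalar multiple of $x_m$. Since $v(x_m)>0$, it is zero, so $d\le m$.

Put $v=v(x_m)$. It remains to show that $p^mv(x_n)\ge v$ for all $n$.
Otherwise take the least $n$ for which $w=p^mv(x_n)$ is less than $v$.
In $E_{m+n}$ the terms with $i>m$ have $j<n$, so their exponents of $t$
are at least $pv$. Hence the monomial $u^vt^w$, which occurs in the term
$i=m$, occurs in $E_{m+n}$. But $u^wt^v$ does not occur, since the
exponents of $u$ in the term $i=m$ are at least $v$. This contradicts
symmetry.
\end{proof}

\begin{proposition}\label{prop-exp}
For $B\subseteq P$ and $L$ perfect, the rule
$Y\mapsto\phi_Y=1+Y+\frac12Y^2$ is a bijection from $V_B(L)$ to the set
of ungraded Hopf algebra maps $L\otimes B^\vee\to\OO_L$. For $B=P$ it
commutes with conjugation by points of $\Spec P^\vee$ over $L$.
\end{proposition}

\begin{proof}
First take $B=P$. A Hopf algebra map is a series $\phi=1+X$ with
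$\phi(t+u)=\phi(u)\phi(t)$, so $X$ is self-commuting. For any
self-commuting $X$ over a field, Lemma~\ref{lem-bound} gives
$\F^{2m}x_n=0$ for all $n$. Hence every product of three factors chosen
from $X(t)$ and $X(u)$ vanishes. The same then holds over the reduced
ring $L$. Therefore the truncated logarithm $X-\frac12X^2$ and the
truncated exponential are mutually inverse, preserve the
self-commuting condition, and exchange multiplicative series with
additive ones. They visibly commute with conjugation.

Now write $\phi_Y=1+\sum x_n\F^n$, so that
$x_n=y_n+\frac12\sum_{i+j=n}y_iy_j^{p^i}$. The exponents in the last
sum have the form $p^a+p^b$, and these are not powers of $p$. So
$x_n^{p^{c_n}}=0$ implies $y_n^{p^{c_n}}=0$. Conversely, if
$Y\in V_B(L)$, then \eqref{eq-AM} shows that each $y_iy_j^{p^i}$ has
height at most $c_{i+j}$, so $x_n^{p^{c_n}}=0$ for all $n$.
\end{proof}

\subsection{Solving the equations}

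We next determine the possible heights of the coefficients of $Y$.

\begin{definition}\label{def-allow}
A bounded sequence $(h_n)_{n\ge1}$ of non-negative integers, with
maximum $r$, is \emph{allowable} in either of the following cases.
\begin{enumerate}
\item We have $h_n=0$ for all $n<r$.
\item There are an integer $m$ with $m<r\le2m$, a set
$I\subseteq\{m,\dots,r-1\}$ containing $m$, and a series
$\gamma=\sum\gamma_j\F^j$ over a field of characteristic $p$, with
$\gamma_0=1$ and inverse $\sum\bar\gamma_j\F^j$, such that
\begin{align}
h_n&=\max\bigl(\{0\}\cup\{r-s: s\in I,\ s\le n,\ \bar\gamma_{n-s}\ne0\}\bigr)
&&(n<r),\label{eq-A1}\\
\max(m,h_n)&=\max\bigl(\{m\}\cup\{r-j: 0\le j<r-m,\ \gamma_j\ne0,\ h_{n-j}=r\}\bigr)
&&(n\ge r).\label{eq-A2}
\end{align}
\end{enumerate}
A \emph{type} records $r$, the case, and in case (b) also $m$, $I$, and
which of the $\gamma_j$ and $\bar\gamma_j$ with $j<r-m$ vanish. There
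are finitely many types for each $r$.
\end{definition}

In case (b) we have $h_n=0$ for $n<m$, $h_m=r-m$, and $h_n\le r-m\le m$
for $n<r$. So every allowable sequence is bounded termwise by the
profile of $Q(r)$. In particular $h_n\le n$.

\begin{proposition}\label{prop-heights}
A sequence is allowable if and only if it is the sequence of heights of
the coefficients of some $Y\in V(K)$, with $K$ a perfect field.
\end{proposition}

\begin{proof}
Let $0\ne Y\in V(K)$ have first nonzero coefficient $y_m$. The maximum
height $r$ is finite by Lemma~\ref{lem-bound}. Put $T=t^{1/p^{r-1}}$,
so that $T^{p^r}=0$, and write
\[
Y=\sum_{0\le s<r}T^{p^s}Z_s,\qquad Z_s=\sum_nz_{sn}\F^n\in K[[\F]],
\qquad Z_0\ne0.
\]
The height of $y_n$ is the largest $r-s$ with $z_{sn}\ne0$, or $0$ if
there is none. The series $Y$ is self-commuting exactly when the matrix
\[
M_{sl}=\sum_{i=m}^{l}z_{si}\F^iZ_{l-i}\qquad(0\le s,l<r)
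\]
is symmetric. If $r\le m$, then $M=0$ and there is no condition. These
series, together with $Y=0$, realize exactly the sequences in case (a).

Suppose that $r>m$, and put $d=r-m$. We have $M_{sl}=0$ for $l<m$, and
hence for $s<m$. If $s<m$ and $z_{si}$ is the first nonzero coefficient
of $Z_s$, then $i\ge r$, since otherwise
$M_{si}=z_{si}\F^iZ_0\neq0$. In particular $y_m$ has height at most
$d$. By Lemma~\ref{lem-bound}, its height is exactly $d$, and $d\le m$.
Thus $y_m=f(T)^{p^m}$ for an additive polynomial $f$ with nonzero
linear term. Taking $f(T)$ as the new coordinate changes neither the
heights nor the self-commuting condition, so we may assume that
$y_m=T^{p^m}$.

For $0<j<d$ we now have $M_{m+j,m}=0$, and therefore
\[
0=M_{m,m+j}=\F^mZ_j+\sum_{i=m+1}^{m+j}z_{mi}\F^iZ_{m+j-i}.
\]
Since $K$ is perfect, induction gives $Z_j=\gamma_j\F^jZ_0$ for scalars
$\gamma_j$, with $\gamma_0=1$. Put $\gamma=\sum_{j<d}\gamma_j\F^j$.
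Then $M_{sl}$ is $\F^lZ_0$ multiplied by the coefficient of $\F^l$ in
$Z_s\gamma$. The series $\F^lZ_0$ are linearly independent over $K$, so
$M$ is symmetric if and only if it is diagonal. We have shown that
\begin{equation}\label{eq-normal}
\begin{aligned}
Z_j&=\gamma_j\F^jZ_0&&\text{for }0\le j<d,\\
Z_s&\equiv0\pmod{\F^r}&&\text{for }0\le s<m,\\
Z_s&\equiv\delta_s\F^s\gamma^{-1}\pmod{\F^r}&&\text{for }m\le s<r,
\end{aligned}
\end{equation}
for scalars $\delta_s$ with $\delta_m=1$. Conversely, any series
satisfying \eqref{eq-normal} has $M$ diagonal and so lies in $V(K)$.

Take $I=\{s:\delta_s\ne0\}$. The last two lines of \eqref{eq-normal}
give \eqref{eq-A1}. The first line determines the heights greater than
$m$, and gives \eqref{eq-A2}. Finally, the coefficients $z_{0n}$ with
$n\ge r$ are unconstrained, and so are the $z_{sn}$ with $s\ge d$ and
$n\ge r$, which account for the heights at most $m$. So every sequence
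in case (b) occurs.
\end{proof}

\begin{lemma}\label{lem-hull}
The least profile above an allowable sequence is allowable, of the same
type.
\end{lemma}

\begin{proof}
In case (a) the sequence $h$ is already a profile. In case (b), put
$h'_n=h_n$ for $n<r$ and $h'_n=\max(m,h_n)$ for $n\ge r$. If $i<m$ or
$j<m$, then $\min(h'_i,h'_j-i)\le0$. Otherwise $i+j\ge r$, and
$h'_j-i\le r-m\le m\le h'_{i+j}$. So $h'$ is a profile, and the least
profile above $h$ lies between $h$ and $h'$. Every sequence between $h$
and $h'$ satisfies \eqref{eq-A1} and \eqref{eq-A2}.
\end{proof}

\subsection{Cohomology}

Write $\mathbb G_{a(r)}=\Spec\Fp[T]/(T^{p^r})$. Its cohomology is
exterior on the classes $h(T^{p^i})$ and polynomial on the classes
$b(T^{p^i})$, for $0\le i<r$.

\begin{theorem}[{\cite[Theorem 1.14]{SFB1}, \cite[Theorem 5.2]{SFB2}}]
\label{thm-sfb}
Let $G$ be an infinitesimal group scheme over $\Fp$ of height at most
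$r$, and let $V_r(G)$ be the affine scheme of homomorphisms
$\mathbb G_{a(r)}\to G$. Send $z\in H^{2k}(G)$ to the function whose
value at $\phi$ is the coefficient of $b(T^{p^{r-1}})^k$ in $\phi^*z$.
This defines a ring map $H^{\mathrm{even}}(G)\to\Fp[V_r(G)]$ whose
kernel is nilpotent and whose image contains all $p^r$th powers.
\end{theorem}

\begin{corollary}\label{cor-even}
Let $B\subseteq P$ have finite profile, and let $L$ be perfect. Ring
maps $H^*(B)_\perf\to L$ correspond bijectively to elements
$Y\in V_B(L)$, where the value of $z\in H^{2k}(B)$ at $Y$ is the
coefficient of $b(t)^k$ in $\phi_Y^*z$. Consequently
$H^*(B)_\perf\cong(R_B)_\perf$, naturally in $B$, with
$b_{ns}=y_{ns}^{p^{s+1}}$.
\end{corollary}

\begin{proof}
The subalgebra of $B^\vee$ generated by $\xi_1,\dots,\xi_N$ is the
coordinate ring of an infinitesimal group scheme $G_N$, and
$H^*(B)=\varinjlim_N H^*(G_N)$. The Hopf algebra $\OO_L$ is the union
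of the algebras $L[T]/(T^{p^r})$ with $T=t^{1/p^{r-1}}$, and in each of
these $T^{p^{r-1}}=t$. So for fixed $N$, the bijections supplied by
Theorem~\ref{thm-sfb} for large $r$ are compatible. They identify ring
maps $H^*(G_N)_\perf\to L$ with Hopf algebra maps $L[G_N]\to\OO_L$. Now
take the limit over $N$ and apply Proposition~\ref{prop-exp}.

By Proposition~\ref{prop-heights}, $y_{ns}=0$ for $s\ge n$. Raising
\eqref{eq-comm} to the power $p^{l+1}$ gives the second family in
\eqref{eq-rel}. So $(R_B)_\perf$ also represents $V_B$ on perfect
algebras.
\end{proof}

When $\xi_n^{p^s}$ is primitive, the value of the cohomology class
$b_{ns}$ at $Y$ is $y_{ns}^{p^{s+1}}$, so our two uses of this symbol
agree. The isomorphism respects bidegrees, as one sees by rescaling $t$
and by rescaling the $\xi_n$ according to their degrees.

\section{Quasi-elementary Hopf algebras}\label{sec-quasi}

Here is the full classification.

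\begin{theorem}\label{thm-class}
A sub-Hopf algebra $Q\subseteq A$ is quasi-elementary if and only if
its profile $(q_n)$ is allowable and $\tau_n=0$ in $Q^\vee$ for all
$n<r=\max_i q_i$. In that case
\begin{equation}\label{eq-kunneth}
H^*(Q)\cong H^*(Q_\ev)\otimes\Fp[a_n:\tau_n\ne0\text{ in }Q^\vee].
\end{equation}
\end{theorem}

\begin{proof}
Either condition implies that the profile is finite. Suppose first that
$Q\subseteq P$. The algebra $Q$ is quasi-elementary exactly when some
prime ideal of $H^*(Q)$ contains no Serre element. By
Corollary~\ref{cor-even}, this means that all Serre elements are
nonzero at some $Y\in V_Q(K)$, with $K$ a perfect field. If $w$ is a
top primitive, then $\phi_Y(w)$ is primitive of height at most one. So
$\phi_Y(w)=\mu t$ for a scalar $\mu$, and $\sigma(w)$ has value $\mu^p$
at $Y$. This vanishes exactly when $Y\in V_{Q/w}(K)$. Thus $Q$ is
quasi-elementary if and only if some $Y\in V_Q(K)$ belongs to no proper
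sub-Hopf algebra, that is, if and only if $(q_n)$ is the least profile
above the heights of some $Y$. Proposition~\ref{prop-heights} and
Lemma~\ref{lem-hull} finish this case.

Now let $Q\subseteq A$ be quasi-elementary. The inclusion
$Q_\ev^\vee\subseteq Q^\vee$ preserves top primitives, so $Q_\ev$ is
quasi-elementary and $(q_n)$ is allowable. For the $\tau_n$ we use the
calculation in \cite[Lemma 2.5(b)]{Pal26}. Let $\tau_i$ be the first
nonzero one, and suppose that $i<r$. Let $n$ be least with $q_n>i$.
Then $\tau_i$ and $\xi_n^{p^i}$ are primitive, and the reduced
coproduct of $\tau_{n+i}$ is $\xi_n^{p^i}\otimes\tau_i$. Hence
$h_{ni}a_i=0$. Steenrod operations give $h_{n,i+j}a_i^{p^j}=0$, and
then $b_{n,i+j}a_i^{p^{j+1}}=0$, for all $j\ge0$. When $i+j=q_n-1$ this
is a vanishing product of Serre elements, a contradiction.

Conversely, if $\tau_n=0$ for $n<r$, then every $\tau_n$ is primitive.
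So $Q^\vee=Q_\ev^\vee\otimes\Lambda_Q^\vee$ as Hopf algebras, which
gives \eqref{eq-kunneth}. Up to scalars, the Serre elements of $Q$ are
those of $Q_\ev$ together with the $a_n$. Hence $Q$ is quasi-elementary
if $Q_\ev$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-quasi}]
The sequence defining $Q(r)$ is allowable. For $r\le1$ it falls under
case (a). For $r\ge2$ take $m=\lceil r/2\rceil$, $I=\{m\}$ and
$\gamma=1-\F$. It is a profile by the proof of Lemma~\ref{lem-hull},
and the condition on the $\tau_n$ following \eqref{eq-AM} is clear. By
Theorem~\ref{thm-class}, $Q(r)$ is quasi-elementary and contains every
quasi-elementary algebra whose profile has maximum $r$. If $r<r'$, then
$Q(r)$ retains $\tau_r$ while $Q(r')$ does not, and $Q(r')$ has the
larger maximum. So neither contains the other.
\end{proof}

Subalgebras of quasi-elementary algebras need not be quasi-elementary.
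For this reason we need two more lemmas to handle a general $C$.

\begin{lemma}\label{lem-finite}
Fix $B\subseteq A$ and $r\ge0$. There are finitely many
quasi-elementary sub-Hopf algebras of $B$ such that every
quasi-elementary $Q\subseteq B$ whose profile has maximum $r$ lies in
one of them.
\end{lemma}

\begin{proof}
Fix one of the finitely many types with maximum $r$, and suppose that
it occurs in $B$. The termwise maximum of the profiles of all
quasi-elementary $Q\subseteq B$ of this type is again allowable of this
type, by inspection of Definition~\ref{def-allow}. The least profile
above it is allowable by Lemma~\ref{lem-hull}, and it is bounded by the
profile of $B$. Retain with it all $\tau_n$ with $n\ge r$ that are
nonzero in $B^\vee$. The result is a quasi-elementary subalgebra of $B$
containing all those of the given type.
\end{proof}

\begin{lemma}\label{lem-normal}
If $Q\subseteq C$ is quasi-elementary, then so is the least
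$C_\infty$-normal sub-Hopf algebra $Q'\subseteq C$ containing $Q$.
\end{lemma}

\begin{proof}
Intersections of $C_\infty$-normal algebras are $C_\infty$-normal, and
$Q\subseteq C\cap D$. So $Q'$ exists and has finite profile. Choose a
prime $\mathfrak p\subset H^*(Q)$ containing no Serre element, and
consider the composite of the coaction $\rho$ with restriction,
\[
H^*(Q')\to C_\infty^\vee\otimes H^*(Q')\to
C_\infty^\vee\otimes\bigl(H^*(Q)/\mathfrak p\bigr).
\]
The target is a domain, so it suffices to show that every Serre element
of $Q'$ has nonzero image.

Let $w$ be a top primitive of $Q'$. Write
$\rho(w)=\sum f_i\otimes w_i$, with the $f_i$ distinct monomials and
the $w_i$ nonzero. Conjugation acts by Hopf algebra automorphisms, so
the $w_i$ are top primitives. They span a subcomodule, so the ideal
they generate defines a proper $C_\infty$-normal subalgebra of $Q'$.
This subalgebra cannot contain $Q$. Hence some $w_i$ is nonzero in
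$Q^\vee$, and the restriction of $\sigma(w_i)$ is not in $\mathfrak p$.
Finally, $\rho(\sigma(w))$ equals $\sum f_i^p\otimes\sigma(w_i)$ if
$|w|$ is even, and $\sum f_i\otimes\sigma(w_i)$ if $|w|$ is odd. In
both cases its image is nonzero.
\end{proof}

Since $Q\mapsto Q'$ preserves inclusions, the limit
$\varprojlim_QH^*(Q)$ is unchanged if we use only the $C_\infty$-normal
quasi-elementary $Q$. This defines the action of $C_\infty$ in
Theorem~\ref{main-strat}, and restriction from $H^*(C\cap D)$ is
equivariant.

\section{Restricting to quasi-elementary Hopf algebras}\label{sec-restrict}

\subsection{Detecting nilpotence}

For $B\subseteq C$, restriction $X\mapsto X{\downarrow}_B$ preserves
smash products, coproducts and finite objects. Moreover
$HB_*X\cong\pi_*(X{\downarrow}_B)$, and $1_{HB}\wedge f=0$ if and only
if $f{\downarrow}_B=0$; see \cite[Chapter 1]{Pal01}.

\begin{proposition}\label{prop-detect}
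A map $f\colon S\to X$ in $\Stable(C^\vee)$ is smash-nilpotent if its
restriction to every quasi-elementary $Q\subseteq C$ is
smash-nilpotent.
\end{proposition}

\begin{proof}
Suppose that $f$ is not smash-nilpotent. Theorem~\ref{thm-pal}, applied
to the smash powers of $f$, shows that $f{\downarrow}_{C\cap D}$ is not
smash-nilpotent either.

The group $\pi_*(W{\downarrow}_B)$ is the cohomology of the subcomplex
of $B^\vee$-primitives in $W$. If $B$ is the intersection of a chain of
algebras $B_\lambda$, then this subcomplex is the union of the
subcomplexes of $B_\lambda^\vee$-primitives. Hence a smash power of $f$
which vanishes over $B$ vanishes over some $B_\lambda$. By Zorn's
lemma, there is a minimal $B\subseteq C\cap D$ over which $f$ is not
smash-nilpotent. We show that $B$ is quasi-elementary, which is a
contradiction.

Work in $\Stable(B^\vee)$, and let $X^\infty$ be the telescope of
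$S\to X\to X\wedge X\to\cdots$. It vanishes over a subalgebra exactly
when $f$ is smash-nilpotent there. Thus $X^\infty\ne0$, while
$H(B/w)\wedge X^\infty=0$ for every top primitive $w$. We now use the
Quillen--Venkov argument \cite{QV}. The spectrum $H(B/w)$ resolves the
subcomodule $\Fp[w]\subseteq B^\vee$. Up to a unit and internal shifts,
$\sigma(w)$ is the class of the extension
\[
0\to\Fp\to\Fp[w]\to\Fp\to0\qquad\text{or}\qquad
0\to\Fp\to\Fp[w]\xrightarrow{\,d/dw\,}\Fp[w]\to\Fp\to0,
\]
according as $|w|$ is odd or even. So the cofiber of $\sigma(w)$ is
built from one or two copies of $H(B/w)$, and $\sigma(w)$ acts
invertibly on $X^\infty$. Since $X^\infty\ne0$, no product of Serre
elements is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-strat}(a)]
Condition (a) of Definition~\ref{def-detect} follows from the
proposition, because a smash-nilpotent homotopy class of a ring
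spectrum is nilpotent. Condition (c) follows by applying the
proposition to the adjoint of $f$ under Spanier--Whitehead duality.

For (b), let $E$ be the endomorphism ring spectrum of the given finite
spectrum, and let $\alpha\in\pi_*E$ be the self-map. By hypothesis, the
telescope $\alpha^{-1}E$ restricts to zero on every quasi-elementary
algebra. So $S\to\alpha^{-1}E$ is smash-nilpotent. As $S$ is finite,
$(\alpha^k)^{\wedge n}=0$ in $\pi_*E^{\wedge n}$ for some $k$ and $n$.
Multiplying gives $\alpha^{kn}=0$.
\end{proof}

\subsection{The $F$-isomorphism}

For $B\subseteq D$, write $\RR_B=(R_B)_\perf$. A point of $\RR_B$ over
a perfect field $K$ consists of a series $Y\in V_{B_\ev}(K)$ and values
for the $a_n$, subject to $a_n=0$ when $n$ is less than the maximum
height of $Y$. Lemma~\ref{lem-hull} and Theorem~\ref{thm-class}
therefore show:
\begin{equation}\label{eq-cover}
\text{every such point factors through $\RR_Q$ for some
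quasi-elementary $Q\subseteq B$.}
\end{equation}

We first put the $a_n$ into cohomology. Grade $B^\vee$ by the number of
factors $\tau_i$. In the Cartan--Eilenberg spectral sequence
\[
H^i(B_\ev;H^j(\Lambda_B))\Rightarrow H^{i+j}(B),\qquad
H^*(\Lambda_B)=\Fp[a_n:\tau_n\ne0\text{ in }B^\vee],
\]
this grading equals $j$, so there are no differentials. Consider the
subring of $H^*(B)$ on which the new grading equals the cohomological
degree. It restricts isomorphically onto the $B_\ev$-invariants of
$\Fp[a_n]$. By \eqref{eq-conj} and the inclusion $B\subseteq D$, these
invariants include every $a_n^{p^n}$. Combining this subring with the
map $H^*(B_\ev)\to H^*(B)$ and Corollary~\ref{cor-even}, we obtain a
map
\[
\theta_B\colon\RR_{B_\ev}\otimes\Fp[a_n]_\perf\to H^*(B)_\perf,
\]
natural in $B$. If $B$ is quasi-elementary, then the source is $\RR_B$,
and $\theta_B$ is an isomorphism by \eqref{eq-kunneth}.

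\begin{proposition}\label{prop-glue}
For every $B\subseteq D$, the map $\theta_B$ induces an isomorphism
$\RR_B\cong H^*(B)_\perf$, and $H^*(B)\to\varprojlim_QH^*(Q)$ is an
$F$-isomorphism.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop-detect}, $H^*(B)_\perf$ embeds in
$\prod_QH^*(Q)_\perf=\prod_Q\RR_Q$. In particular, the map to the limit
has nil kernel. The products $a_ib_{ns}$ with $i\le s$ vanish in each
$\RR_Q$, so $\theta_B$ factors through $\RR_B$. The induced map is
injective by \eqref{eq-cover}.

Let $x=(x_Q)$ be a homogeneous element of the limit, of even total
degree and internal degree $e$. The limit is $\Fp$ in internal degree
zero, so we may assume that $e>0$. Choose $N$ with $2(p^N-1)>e$, and
put $B_0=B_{\ge N}$. Then $x_Q=0$ whenever $Q\subseteq B_0$. This
covers every quasi-elementary $Q$ whose profile has maximum $r\ge2N$,
because such a $Q$ lies in $Q(r)$. By Lemma~\ref{lem-finite}, the
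remaining $Q$ lie in finitely many quasi-elementary algebras
$B_1,\dots,B_k\subseteq B$.

Write $\RR_{B_i}=\RR_B/J_i$, where $J_i$ is generated by the $p$-power
roots of the omitted variables. Then
$\RR_{B_i\cap B_j}=\RR_B/(J_i+J_j)$. Put $x_0=0\in\RR_{B_0}$, and for
$i>0$ let $x_i\in\RR_{B_i}$ be the class of $x_{B_i}$. The elements
$x_i$ and $x_j$ agree on every quasi-elementary subalgebra of
$B_i\cap B_j$. By \eqref{eq-cover}, they agree modulo $J_i+J_j$.

In a perfect ring, a sum of radical ideals is radical, so the radical
ideals form a distributive lattice under sum and intersection. The
Chinese remainder theorem therefore gives $\tilde x\in\RR_B$ lifting
all the $x_i$. The element $\theta_B(\tilde x)$ restricts to $x_Q$ in
$H^*(Q)_\perf$ for every $Q$. Taking $x$ to come from $H^*(B)$, we see
that $\theta_B$ is onto.

For general $x$, choose $a$ so that $\theta_B(\tilde x)^{p^a}$ is
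represented by some $z\in H^*(B)$. Then $z$ is nilpotent over $B_0$,
and $z-x_{B_i}^{p^a}$ is nilpotent over $B_i$ for $1\le i\le k$. A
single further $p$-power kills these finitely many elements. So for
large $c$, the class $z^{p^c}$ restricts to $x_Q^{p^{a+c}}$ for every
$Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-strat}(b)]
Put $B=C\cap D$, which contains every quasi-elementary subalgebra of
$C$. The first map is an $F$-isomorphism by
Proposition~\ref{prop-glue}. The second is the composite
\[
H^*(C)\to H^*(B)^C\to H^*(B)^{C_\infty}\to
\Bigl(\varprojlim_QH^*(Q)\Bigr)^{C_\infty}.
\]
Each of these maps is an $F$-isomorphism, by Theorem~\ref{thm-pal} and
Lemma~\ref{lem-inv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-ring}]
Again put $B=C\cap D$, so that $R_B=R_C$. Proposition~\ref{prop-glue}
gives the first isomorphism. The perfection of
$C_\infty^\vee\otimes H^*(B)$ is reduced, so we may compute the coaction
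at points $g$ of $\Spec C_\infty^\vee$ over perfect fields.

Conjugation by $g$ preserves the grading by the number of $\tau_i$, and
it commutes with the maps $\Lambda_B\to B\to B_\ev$. So \eqref{eq-conj}
gives the formula for $a_n$. On the even part, conjugation replaces
$\phi_Y$ by $\phi_{g^{-1}Yg}$. Writing $g^{-1}=\sum\bar g_i\F^i$, the
coefficient of $t^{1/p^s}\F^n$ in $g^{-1}Yg$ is
\[
\sum_{i+j+k=n}\bar g_i\,y_{j,s+i}^{p^i}\,g_k^{p^{i+j}}.
\]
Its $p^{s+1}$st power is the formula for $b_{ns}$. These formulas
preserve the subring $R_C\subseteq\RR_C$. The second isomorphism now
follows from Theorem~\ref{thm-pal} and Lemma~\ref{lem-inv}.
\end{proof}

\section{Discussion}\label{sec-disc}

\subsection{Products which are not nilpotent}

The following answers \cite[Question 7.3]{Pal26} in the negative, in
every case. The case $s=0$ is Wilkerson's \cite[6.3]{Wil}.

\begin{corollary}\label{cor-question}
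Fix $0\le s<m$ and $n>s+m$. Let $B\subseteq P$ have finite profile with
$c_m=s+1$ and $c_n=s+m+1$, and suppose that $\xi_m^{p^s}$ and
$\xi_n^{p^{s+m}}$ are primitive in $B^\vee$. Then $b_{ms}b_{n,s+m}$ is
not nilpotent in $H^*(B)$.
\end{corollary}

\begin{proof}
Put $r=s+m+1$, $T=t^{1/p^{r-1}}$, and $Y=T^{p^m}\F^m+T\F^n$. Since
$r\le\min(2m,n)$, we have $Y(u)Y(t)=t^{1/p^s}u^{1/p^s}\F^{m+n}$. This
is symmetric, so $Y\in V_B(\Fp)$. Both classes take the value $1$ at
$Y$.
\end{proof}

For the profile $(0,2,0,4,0,2,0,0,\dots)$, singled out in \cite{Pal26},
this can be checked by hand. The assignment
\[
\xi_2\mapsto T^{p^2},\qquad \xi_4\mapsto T,\qquad
\xi_6\mapsto\tfrac12T^{2p^2}
\]
is a Hopf algebra map to $\Fp[T]/(T^{p^4})$. It sends both Serre
elements, $b_{21}$ and $b_{43}$, to the polynomial generator
$b(T^{p^3})$. So this algebra is quasi-elementary, contrary to
\cite[Conjecture 7.1]{Pal26}, and the relation $b_{21}b_{43}=0$
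predicted in \cite[Conjecture 7.2]{Pal26} fails.

\subsection{Some classes in $H^*(A)$}

Palmieri suggested that a power of each $b_{n,n-1}\in H^*(D)$ lifts to
$H^*(A)$ \cite[Guess 7.7]{Pal26}. We can confirm this and decide which
products of the lifts survive.

\begin{corollary}
For each $n\ge1$, some $p^k$th power of $b_{n,n-1}\in H^*(D)$ lifts to
a non-nilpotent class $z_n\in H^*(A)$. For $m<n$, the product $z_mz_n$
is non-nilpotent if and only if $n=2m$.
\end{corollary}

\begin{proof}
The element $b_{n,n-1}\in R_A$ is invariant by the formula in
Theorem~\ref{main-ring}, and it is nonzero at $Y=t^{1/p^{n-1}}\F^n$.
This gives $z_n$.

The product $z_mz_n$ is non-nilpotent exactly when some allowable
sequence has $h_m=m$ and $h_n=n$. Such a sequence has maximum
$r\ge n>m$, so it falls under case (b), with first nonzero entry in
some position $m'\le m$. For $i<r$ we have $h_i\le r-m'\le m'$. Taking
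$i=m$ gives $m'=m$ and $r=2m$. Since $h_n>m$, we must have $n\ge r$,
and so $n=2m$. Conversely, for $n=2m$ use the series in the proof of
Corollary~\ref{cor-question} with $s=m-1$.
\end{proof}

\subsection{What remains}

Theorem~\ref{main-ring} is the odd primary counterpart of the explicit
mod $2$ description in \cite{Pal99}. As in that paper, we do not obtain
generators for the ring of invariants. Litterell \cite{Lit} has used
the mod $2$ theory to classify the thick subcategories of finite
objects in $\Stable(A^\vee)$. We do not treat the odd primary version
of that problem here.

\appendix
\section{Nilpotence of $b_{nn}$ at all odd primes}

The next theorem is the unpublished result quoted as
\cite[Theorem 4.1]{Pal26}, where a proof is given for $p=3$. We have
not seen the proof of Burklund, Levy and Pstr\k{a}gowski. The one below
uses nothing from Sections~\ref{sec-one}--\ref{sec-disc}.

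\begin{theorem}[Burklund--Levy--Pstr\k{a}gowski]\label{thm-blp}
The class $b_{nn}\in H^2(P_{\ge n})$ is nilpotent.
\end{theorem}

We deduce it from a detection theorem for unipotent groups which need
not be finite.

\begin{theorem}\label{thm-unip}
Let $U$ be a unipotent affine group scheme of finite type over $\Fp$,
and let $\alpha\in H^2(U)$ be non-nilpotent. There are an algebraically
closed field $K$ and a closed subgroup scheme $H\subseteq U_K$ such
that $K[H]$ is generated as an algebra by primitive elements and
$\alpha|_H$ is non-nilpotent.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-blp}]
The class $b_{nn}$ is pulled back from
$U=\Spec\Fp[\xi_n,\dots,\xi_{pn}]$. So it suffices to show that
$\xi_n^{p^n}=0$ in $K[H]$ for every $H\subseteq U_K$ whose coordinate
ring is generated by primitives. Such a ring is cocommutative, so the
reduced coproduct $\xi_n^{p^n}\otimes\xi_n$ of $\xi_{2n}$ is symmetric.
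Hence $\xi_n^{p^n}=\mu\xi_n$ for some $\mu\in K$. Also, $H(K)$ has
exponent dividing $p$, and
\[
(1+g_n\F^n+\cdots)^p=1+g_n^{1+p^n+\dots+p^{(p-1)n}}\F^{pn}+\cdots.
\]
So $\xi_n$ vanishes on $H(K)$, and is therefore nilpotent in $K[H]$.
This forces $\mu\xi_n=0$.
\end{proof}

The proof of Theorem~\ref{thm-unip} adapts the strategy of Serre
\cite{Serre} and Quillen--Venkov \cite{QV}, which was developed for
finite group schemes in \cite{SFB2,Ben}. The main extra point is to
handle surjections onto all of $\Ga$.

Fix a field $K$ and a closed subgroup scheme $H\subseteq U_K$. We work
in the bounded derived category of finite-dimensional $H$-modules,
which is generated by $K$. For $c\in H^2(H)$, let $X/c$ be the cone of
$c\colon X[-2]\to X$, and write $X/(c_1,\dots,c_j)$ for the iterated
cone. Put
\[
\mathcal L(X)=H^*(H;X)[\alpha^{-1}].
\]
Long exact sequences give the following facts. If $\mathcal L(X)=0$,
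then $\mathcal L(X\otimes X')=0$ for all $X'$. The group
$\mathcal L(X/c)$ vanishes exactly when $c$ is invertible on
$\mathcal L(X)$. The class $c$ acts nilpotently on $\mathcal L(X/c)$,
and so does any class which acts nilpotently on $\mathcal L(X)$.

\begin{lemma}\label{lem-QV}
Let $z\in K[H]$ be a nonzero primitive, and let $H'$ be the kernel of
$z\colon H\to\Ga$. If $\alpha|_{H'}$ is nilpotent, then
$\mathcal L(E_j)=0$ for some $j$, where
$E_j=K/(b(z),b(z^p),\dots,b(z^{p^{j-1}}))$.
\end{lemma}

\begin{proof}
Let $W_j\subset K[x]=K[\Ga]$ be the module of polynomials of degree
less than $p^j$, and regard it as an $H$-module through $z$. We have
$H^*(H')=H^*(H;K[z])$. The module $K[z]=K[H/H']$ is either the union of
the $W_j$ or isomorphic to one of them. So some $\alpha^N$ maps to zero
in some $H^*(H;W_j)$. It therefore factors through the connecting map
$\iota\colon(W_j/K)[-1]\to K$. Then $\alpha^{Nk}\otimes1_{E_j}$ factors
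through $\iota^{\otimes k}\otimes1_{E_j}$, and it suffices to show that
the latter map vanishes for large $k$.

This map is pulled back from $\Ga$, so we may take $H=\Ga$ and $z=x$.
Give $x$ weight one. The ring $H^*(\Ga)$ is exterior on the
$h(x^{p^i})$, of weight $p^i$, and polynomial on the $b(x^{p^i})$, of
weight $p^{i+1}$. The module $H^*(\Ga;E_j)$ is its quotient by the
first $j$ polynomial generators. So in cohomological degree $s$, it
vanishes in weights less than $p^j(s-j)$.

The source of $\iota^{\otimes k}\otimes1_{E_j}$ is built from finitely
many copies of $K$. These lie in degrees at least $k$ and have weights
at most $k(p^j-1)+c$, with $c$ independent of $k$. For large $k$ we
have $k(p^j-1)+c<p^j(k-j)$. Then there are no nonzero weight-preserving
maps from this source to $E_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-unip}]
Choose an algebraically closed $K$ and a subgroup scheme
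$H\subseteq U_K$ such that $\alpha|_H$ is non-nilpotent, but $\alpha$
is nilpotent on every proper closed subgroup scheme of $H_{K'}$, for
every extension field $K'$. This is possible because otherwise, over
the union of a tower of fields, $U$ would have an infinite strictly
decreasing chain of closed subschemes. The property persists when we
enlarge $K$. Let $z_1,z_2,\dots$ be a basis, finite or countable, of
the space $\Pi$ of primitives in $K[H]$.

\emph{Step 1: assigning values to the classes $b(z)$.} We claim that
after enlarging $K$, there are $\lambda_i\in K$ such that
$\mathcal L(X_r)\ne0$ for all $r$, where
\[
X_r=K/\bigl(b(z_1)-\lambda_1\alpha,\dots,b(z_r)-\lambda_r\alpha\bigr).
\]
Suppose that $M=\mathcal L(X_r)\ne0$, and let $w$ be the operator
$b(z_{r+1})/\alpha$ on $M$. If $w-\lambda$ fails to be invertible for
some $\lambda\in K$, take $\lambda_{r+1}=\lambda$. Otherwise $M$ is a
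vector space over the rational function field $K(w)$. In that case let
$K'$ be an algebraic closure of $K(\lambda)$, with $\lambda$
transcendental. The element $w-\lambda$ is not a unit of
$K(w)\otimes_KK'$, so it is not invertible on $M\otimes_KK'$. Replace
$K$ by $K'$ and take $\lambda_{r+1}=\lambda$. Passing to the union of
these fields proves the claim.

Let $y\colon\Pi\to K$ be the linear form with
$y(z_i)=\lambda_i^{1/p}$. For each $z\in\Pi$, the class
$b(z)-y(z)^p\alpha$ acts nilpotently on $\mathcal L(X_r)$ when $r$ is
large. Hence every homogeneous polynomial relation among the classes
$b(z)$ is satisfied by the scalars $y(z)^p$.

\emph{Step 2: the linear forms $y_e(z)=y(z^{p^e})^{1/p^e}$, for
$e\ge0$, have no common zero other than $0$.} Suppose that $z\ne0$ is a
common zero. By the choice of $H$ and Lemma~\ref{lem-QV}, some
$\mathcal L(E_j)$ vanishes, and so $\mathcal L(X_r\otimes E_j)=0$ for
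all $r$. On the other hand, for large $r$ the classes
$b(z),\dots,b(z^{p^{j-1}})$ act nilpotently on $\mathcal L(X_r)\neq0$.
Taking their cones one at a time gives
$\mathcal L(X_r\otimes E_j)\ne0$, a contradiction.

\emph{Step 3: there are no relations in degree two.} Let
$\Gamma\subseteq K[H]$ be the subalgebra generated by $\Pi$. It is the
restricted enveloping algebra of $\Pi$, so as a coalgebra it is the
tensor product of the $K[z_i]/(z_i^p)$. Every element of
$H^2(\Spec\Gamma)$ therefore has the form
\[
\sum_{i<j\le r}\mu_{ij}h(z_i)h(z_j)+b(z),\qquad z\in\Pi.
\]
Suppose that this element vanishes in $H^2(H)$, and extend $\mu$ to an
alternating matrix. Applying $\beta\PP^0$ gives
$\sum_{i,j}\mu_{ij}^p\,b(z_i)h(z_j^p)=0$. Fix $d\ge1$ and $e\ge0$.
Apply the $d-1$ operations $\PP^1,\PP^p,\dots,\PP^{p^{d-2}}$, then
$\beta\PP^{p^{d-1}}$, and then $\PP^0$ a total of $e$ times. The result
is
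\[
\sum_{i,j}\mu_{ij}^{p^{d+e+1}}\,b(z_i^{p^e})^{p^d}\,b(z_j^{p^{d+e}})=0.
\]
Substituting the values from Step 1 and taking $p^{d+e+1}$st roots, we
find that
\[
\sum_{i,j}\mu_{ij}\,y_e(z_i)\,y_{d+e}(z_j)=0.
\]
By Step 2, the vectors $(y_e(z_1),\dots,y_e(z_r))$ span $K^r$. Hence
$\mu=0$. Now $b(z)=0$ in $H^2(H)$, so $b(z^{p^e})=0$ for all $e$. Steps
1 and 2 then give $z=0$. Thus $H^2(\Spec\Gamma)\to H^2(H)$ is
injective.

Finally, suppose that $\Gamma\ne K[H]$. Choose $x\notin\Gamma$ in the
augmentation ideal, in the lowest possible stage of the coradical
filtration. Its reduced coproduct lies in $\Gamma\otimes\Gamma$, and is
a cocycle which bounds over $K[H]$. By Step 3, it is also the reduced
coproduct of some $x'\in\Gamma$. Then $x-x'$ is primitive, so
$x\in\Gamma$. This contradiction shows that $\Gamma=K[H]$.
\end{proof}

\end{document}
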